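\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\bp}{\noindent {\sc Proof: }}
\newcommand{\eop}{\nopagebreak \hspace*{\fill}{$\diamond$} \medskip}
\begin{document}
\title{On homotopy invariants of topological combings of four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The flow of a nowhere zero vector field is covered by flow boxes, and flows with this property make sense on topological manifolds. We call their homotopy classes, for the $C^0$ topology, topological combings. We classify the topological combings of closed $4$-manifolds. They correspond bijectively to the pairs made of a smooth structure and a homotopy class of nowhere zero vector fields, up to isotopy. Thus the smooth structure is a homotopy invariant of the flow. It is also locally constant: a homeomorphism that almost conjugates a smooth flow to a given nonsingular one is isotopic to a diffeomorphism. For a vector field with finitely many zeros, a $C^0$ neighborhood of the flow determines the smooth manifold up to connected sum with a homotopy sphere. Finally, closed $4$-manifolds that carry topologically equivalent vector fields with hyperbolic zeros are diffeomorphic. No assumption is made on the recurrence of the flows.
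\end{abstract}

\section{Introduction}

\subsection{General introduction}

Throughout, $X$ is a closed connected topological $4$-manifold with a distance $d$. It need not be orientable. A \emph{flow} on $X$ is a continuous action $\phi=(\phi_s)_{s\in\RR}$ of $\RR$. Flows are topologized by uniform convergence on $[-1,1]\times X$. A \emph{flow box} of $\phi$ is an open embedding $b\colon \Delta\times J\to X$, where $\Delta$ is $\RR^3$ or an open ball of $\RR^3$ and $J$ is an open interval, such that
$$\phi_s(b(y,t))=b(y,t+s)\qquad\mbox{whenever } t,\,t+s\in J.$$
A flow is \emph{locally flat} if its flow boxes cover $X$. Let $\CF(X)$ be the space of locally flat flows. A \emph{topological combing} of $X$ is a path component of $\CF(X)$.

For a smooth manifold, the word \emph{combing} refers to a homotopy class of nowhere zero vector fields. In \cite{Le}, Lescop describes the classification of the combings of $3$-manifolds and relates their Gompf invariant to the $\Theta$-invariant, which is defined in the two-point configuration space. The unit tangent bundle is the link of the diagonal in that space, so a combing can be read from the short orbit segments of a flow. All these invariants therefore survive $C^0$ deformations of the flow. One may ask whether a flow has further homotopy invariants, which the tangent bundle does not see.

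We answer this question in dimension four. There is exactly one further invariant, and it is the smooth structure. We then allow zeros, so that the results apply to all closed smooth $4$-manifolds, and we show that the topological dynamics of a generic vector field determines the manifold up to diffeomorphism.

\subsection{Conventions and notations}

Manifolds have no boundary unless one is mentioned. An open embedding is \emph{smooth} on an open set if it is a local $C^\infty$ diffeomorphism there. ``Near $A$'' means on a neighborhood of $A$. When the maps of a sequence are defined near $A$, or satisfy an identity near $A$, the neighborhood does not depend on the index $n$. Convergence is uniform, and assertions about sequences are made for $n$ large enough.

A continuous function $f$ is \emph{differentiable along} $\phi$ if $\dot f=\frac{d}{ds}(f\circ\phi_s)_{|s=0}$ exists and is continuous. Smooth bump functions in flow boxes provide partitions of unity of this kind. In a flow box, convolution approximates $f$ and $\dot f$ simultaneously by a smooth function and its derivative. A \emph{transverse ball} is the image under a flow box of $(\mbox{a closed ball})\times\{t\}$.

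\subsection{Expanded introduction}

Consider the pairs $(\sigma,V)$ where $\sigma$ is a smooth structure on $X$ and $V$ is a nowhere zero $\sigma$-smooth vector field. Say that $(\sigma,V)$ and $(\sigma',V')$ are equivalent if there is a diffeomorphism $g\colon(X,\sigma)\to(X,\sigma')$, topologically isotopic to the identity, such that $g_*V$ and $V'$ represent the same combing. Let $\CS(X)$ be the set of equivalence classes. Our main theorem is proved in Subsection~\ref{subpfmain}.

\begin{theorem}\label{thmmain}
Mapping $(\sigma,V)$ to the flow of $V$ induces a bijection from $\CS(X)$ to the set of topological combings of $X$. Every topological combing is open in $\CF(X)$.
\end{theorem}

Most of the work lies in the injectivity and in the openness. Together they give a rigidity statement, in which nothing is assumed on derivatives.

\begin{corollary}\label{corrig}
Let $X$ be smooth, and let $\phi$ be the flow of a nowhere zero vector field $V$. There is $\varepsilon>0$ with the following property. Let $\phi'$ be the flow of a vector field $V'$ on a smooth manifold $X'$, and let $h\colon X\to X'$ be a homeomorphism such that
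\begin{equation}\label{eqclose}
d\big(h^{-1}\phi'_sh(x),\phi_s(x)\big)<\varepsilon\qquad\mbox{for all } x\in X,\ |s|\le 1.
\end{equation}
Then $h$ is isotopic to a diffeomorphism that maps the combing of $V$ to the combing of $V'$.
\end{corollary}

A flow without fixed point assigns to each point a short path that starts there and does not come back. This is a \emph{nonsingular path field} \cite{Br}. For any smooth structure, the homotopy classes of such path fields are the combings, by Nash \cite{Na}. The next corollary shows that flows obey no $h$-principle with respect to path fields.

\begin{corollary}\label{corinf}
On $K3\,\sharp\,12(S^1\times S^3)$, every homotopy class of nonsingular path fields is induced by infinitely many topological combings.
\end{corollary}

For vector fields with zeros, Corollary~\ref{corrig} takes the following form, which is proved in Subsection~\ref{subpfzeros}.

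\begin{theorem}\label{thmzeros}
Let $X$ be smooth, and let $\phi$ be the flow of a vector field whose zero set is finite and non-empty. There is $\varepsilon>0$ such that the following conditions on a smooth manifold $X'$ are equivalent.
\begin{itemize}
\item There are a smooth flow $\phi'$ on $X'$ and a homeomorphism $h\colon X\to X'$ that satisfy \eqref{eqclose}.
\item $X'$ is diffeomorphic to $X\sharp\Sigma$ for a homotopy $4$-sphere $\Sigma$.
\end{itemize}
\end{theorem}

Two vector fields are \emph{topologically equivalent} if a homeomorphism maps the oriented orbits of one onto the oriented orbits of the other. In Section~\ref{sechyp}, we remove the homotopy sphere for such equivalences.

\begin{theorem}\label{thmhyp}
Two closed smooth $4$-manifolds that carry topologically equivalent smooth vector fields with hyperbolic zeros are diffeomorphic.
\end{theorem}

The hypothesis on the zeros holds for an open dense set of vector fields on any closed manifold. These results fail in higher dimensions. If $\Sigma^7$ is an exotic sphere, the rotations of the first factors of $S^1\times S^7$ and $S^1\times\Sigma^7$ are topologically conjugate, and the manifolds are not diffeomorphic. See Gompf \cite{Go} for other examples of flows that are equivalent topologically and not smoothly.

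The closest earlier results that we know concern special dynamics. For gradient-like Morse--Smale fields, Theorem~\ref{thmhyp} amounts to the classical fact that a topological handle decomposition of a $4$-manifold determines a smooth structure; see Prishlyak \cite{Pr} for the classification of these fields. Galkin and Pochinka \cite{GP} use a similar decomposition to smooth the $4$-manifolds that carry so-called regular flows. Espinar and Rosenberg \cite[Section 5]{ER} observe that a smooth manifold homeomorphic to $T^4$ is standard if a smooth flow is transverse to the transported linear foliation by hyperplanes.

A general flow gives no such decomposition. However, it increases some function $f$ outside finitely many disjoint thin flow boxes. We transport $f$ to the nearby flows, and we compare smooth structures one level of $f$ at a time, with three-dimensional theorems. Cutting all the orbits with disjoint transversals goes back to Wilson \cite{Wi}, and it underlies the description of combings by branched spines \cite{BP}. Producing sections by averaging is due to Whitney \cite{Wh}. Lemma~\ref{lemglue} follows Siebenmann \cite{Si} and the gluing step of Perelman's stability theorem \cite{Ka}. Lemma~\ref{lemlevel} is a case of the sliced smoothing theory of \cite{KS}. We prove both in the form that we need.

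Our results do not cover all continuous flows without fixed point. In dimension four, the local sections of such a flow are generalized manifolds that need not be manifolds \cite{Ch,CO}. We do not know whether the smooth structure is invariant under homotopies that pass through such flows.

\section{Levels and flow boxes}

\subsection{Four classical theorems}

The first theorem is due to Moise, Bing and Munkres \cite{Mo,Bi,Mu}. See also \cite{Ham}.

\begin{theorem}\label{thmmoise}
Let $A$ be a closed subset of a $3$-manifold $M$. Any smooth structure given near $A$ extends to $M$. If $g\colon M\to M'$ is an open embedding of smooth $3$-manifolds that is smooth near $A$, and if $Q\subset M$ is compact, then there is an arbitrarily small isotopy $(d_s)$ of $M$, with $d_0=\Id$ and compact support in $M\setminus A$, such that $g\circ d_1$ is smooth near $A\cup Q$.
\end{theorem}

For a compact $3$-manifold, the inclusion of the diffeomorphisms into the homeomorphisms, relative to the boundary, is a weak homotopy equivalence, by Cerf and Hatcher \cite{Ce,Hat}. We use the following consequence.

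\begin{theorem}\label{thmcerf}
A compactly supported topological isotopy of a smooth $3$-manifold, from the identity to a diffeomorphism, is homotopic to a smooth isotopy, with fixed ends and with compact support.
\end{theorem}

The next statement is the deformation theorem of Edwards and Kirby \cite[Theorem 5.1]{EK}, written in terms of ambient homeomorphisms. It holds in every dimension.

\begin{theorem}\label{thmek}
Let $U$ be an open subset of a manifold $M$, let $P\subset U$ be compact, and let $A_1,\dots,A_r$ be closed sets with neighborhoods $A_1^+,\dots,A_r^+$. There are an open neighborhood $\CN$ of the inclusion among the open embeddings $k\colon U\to M$, for the compact-open topology, and homeomorphisms $\gamma_s(k)$ of $M$, which depend continuously on $(s,k)\in[0,1]\times\CN$ and are supported in a fixed compact subset of $U$, such that
\begin{itemize}
\item $\gamma_s(k)=\Id$ if $s=0$ or if $k$ is the inclusion,
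\item $\gamma_1(k)=k$ on $P$,
\item $\gamma_s(k)=\Id$ on $A_i$ whenever $k=\Id$ on $U\cap A_i^+$.
\end{itemize}
\end{theorem}

A map $\pi\colon M\to \Lambda$ to a metric space is an \emph{$\varepsilon$-equivalence} if it has a homotopy inverse for which the tracks of both homotopies have diameter less than $\varepsilon$, when measured in $\Lambda$. The last theorem is the three-dimensional case of the Chapman--Ferry approximation theorem. Jakobsche \cite{Ja} reduced it to the Poincar\'e conjecture, which Perelman proved. See \cite[Section 4.3]{LN} for this formulation.

\begin{theorem}\label{thmalpha}
Let $\Lambda$ be a closed $3$-manifold with a distance. For any $\alpha>0$ there is $\varepsilon>0$ such that every $\varepsilon$-equivalence from a closed $3$-manifold to $\Lambda$ is $\alpha$-close to a homeomorphism.
\end{theorem}

\subsection{On level-preserving embeddings}

\begin{lemma}\label{lemglue}
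Let $C$ and $D$ be compact subsets of $X$, and let $f$, $f_n$ be real functions. Assume that $D$ lies in a chart $\RR^3\times J$ in which $f$ is the projection to $J$. Let $u_n$ and $v_n$ be open embeddings, defined near $C$ and near $D$ respectively, that converge to the inclusions and satisfy $f_nu_n=f$ and $f_nv_n=f$. Then there are open embeddings $w_n$ defined near $C\cup D$ that converge to the inclusion, such that $f_nw_n=f$ and $w_n=u_n$ near $C$.
\end{lemma}
\bp
The embeddings $k_n=v_n^{-1}u_n$ are defined near $C\cap D$, preserve $f$, and converge to the inclusion. Write $k_n(y,t)=(k_{n,t}(y),t)$. Cover $C\cap D$ by the interiors of compact products $P_j\times I_j$, $1\le j\le m$, that lie in the domain of the $k_n$. Apply Theorem~\ref{thmek} to a compact neighborhood $P$ of $P_1$, and set
$$\Gamma_{1}(y,t)=\big(\gamma_{\lambda(t)}(k_{n,t})(y),t\big),$$
where the bump function $\lambda$ equals $1$ on $I_1$ and is supported close to $I_1$. Then $\Gamma_1^{-1}k_n$ is the identity on $P\times I_1$. Repeat this for $\Gamma_1^{-1}k_n$ and $P_2\times I_2$, and so on. The last property in Theorem~\ref{thmek} ensures that the previous normalizations persist, on slightly smaller neighborhoods of the $P_i$. The product $\bar k_n=\Gamma_1\cdots\Gamma_m$ is a homeomorphism of $X$ that preserves $f$, converges to $\Id$, and equals $k_n$ near $C\cap D$.

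Set $w_n=u_n$ near $C$ and $w_n=v_n\bar k_n$ near $D$. These maps converge to the inclusion, and they are injective on each set of a fixed open cover of $C\cup D$. So they are injective near $C\cup D$.
\eop

\begin{lemma}\label{lemlevel}
Let $H\colon Y\to Y'$ be a homeomorphism of smooth $4$-manifolds, and let $f\colon Y\to\RR$ and $f'\colon Y'\to\RR$ be smooth submersions with $f'H=f$. Assume that $H$ is smooth near a closed set $C$, and let $K$ be compact. Then a level-preserving isotopy with compact support in $Y\setminus C$ makes $H$ smooth near $C\cup K$.
\end{lemma}
\bp
Let $C^+$ be a closed neighborhood of $C$ near which $H$ is smooth. Choose vector fields $\xi$ and $\xi'$ with $\xi f=1$ and $\xi'f'=1$, such that $H_*\xi=\xi'$ near $C^+$. Their flows identify nearby levels over compact sets. Near a compact part of a level, $H$ then becomes a continuous family $(H_t)$ of open embeddings of $3$-manifolds, which is locally independent of $t$ near $C^+$.

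Fix $a\in\RR$ and set $e=H_a$. In $f^{-1}(a)$, choose compact sets $A\subset\Int C^+$ and $R\subset Y\setminus C$ whose union is a neighborhood of $K\cap f^{-1}(a)$. In this level, also choose a compact neighborhood $A^+\subset \Int C^+$ of $A$, and an open neighborhood $U$ of $R$ whose closure is compact and misses $C$. Apply Theorem~\ref{thmek} to compact neighborhoods $P\subset U$ of $R$ and $A_1\subset\Int A^+$ of $A$. If $I$ is a short closed interval around $a$, then
\begin{itemize}
\item $K\cap f^{-1}(I)\subset(A\cup R)\times I$ and $A^+\times I\subset C^+$,
\item $e(\overline U)\times I$ misses $H(C)$,
\item $k_t=e^{-1}H_t$ belongs to $\CN$ for $t\in I$.
\end{itemize}
Cover $f(K)$ by consecutive intervals $[t_{j-1},t_j]$, each of which lies in such an $I$. The three properties persist, with the same $e$, under small changes of $H$ away from $C^+$.

We first treat a level $t_j$. Let $Q$ be the union of the sets $\overline U$ of the adjacent intervals, seen in this level. Apply Theorem~\ref{thmek} to a compact neighborhood of $Q$, relative to a neighborhood of $C^+$, and replace $H_t$ by $H_t\circ\gamma_{\lambda(t)}(H_{t_j}^{-1}H_t)^{-1}$. Here $\lambda$ equals $1$ near $t_j$ and has very small support. Now $H_t=H_{t_j}$ near $Q$ for $t$ near $t_j$. Next precompose $H_t$ with $d_{\lambda(t)}$, where $(d_s)$ is given by Theorem~\ref{thmmoise} for $H_{t_j}$ and $Q$, again relative to a neighborhood of $C^+$. After these arbitrarily small changes, $H_t$ is smooth and independent of $t$ near $Q$, for $t$ near $t_j$.

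We now treat an interval, say $[t_0,t_1]$. The homeomorphisms
$$g_t=e\circ\gamma_1(k_t)\circ\gamma_1(k_{t_0})^{-1}\circ e^{-1}$$
form an isotopy from the identity, with compact support in $M=e(U\setminus A)$. It is stationary near both ends, and $H_t=g_tH_{t_0}$ on $P$. In particular $g_{t_1}$ is smooth near $H_{t_0}(R)$. By Theorem~\ref{thmmoise}, there is a path $\delta$ from $g_{t_1}$ to a diffeomorphism, with compact support in $M$, that is stationary near $H_{t_0}(R)$. By Theorem~\ref{thmcerf}, the path $(g_t)$ followed by $\delta$ is homotopic to a smooth isotopy. Follow this smooth isotopy by the reverse of $\delta$, and reparametrize so that the path is stationary near the ends and near the junction. We get a path $(g'_t)$ that is homotopic to $(g_t)$ with fixed ends, and that is smooth near $H_{t_0}(R)\times[t_0,t_1]$.

Replace $H_t$ by $g'_tg_t^{-1}H_t$. This changes $H$ by a level-preserving isotopy of $Y'$ with compact support in $M\times\,]t_0,t_1[$. So nothing changes near $C$, near $A\times[t_0,t_1]$, or over the other intervals. Near $R$ the new family is $g'_tH_{t_0}$, which is smooth.
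\eop

\subsection{On the flow boxes of nearby flows}

\begin{lemma}\label{lembox}
Let $b$ be a flow box of a flow $\phi$. Let $\phi^n$ be flows that converge to $\phi$, such that every point not fixed by $\phi^n$ lies in a flow box of $\phi^n$. Then the restriction of $b$ to any relatively compact product $\Delta_0\times J_0$ is a limit of flow boxes $b_n$ of the $\phi^n$. If $\phi^n$ is smooth on the image of $b$ for a smooth structure $\sigma_n$, then $b_n$ can be chosen smooth for $\sigma_n$.
\end{lemma}
\bp
Work in the coordinates $(y,t)\in\RR^3\times J$ of $b$. Let $\Delta(r)$ denote the open ball of radius $r$ centered at $0$. We may assume that $0\in J_0$, that $\Delta_0\subset\Delta(R-1)$, and that $[-4\tau,4\tau]\subset J$. On $\Delta(R+2)\times\,]-2\tau,2\tau[$, set
$$\ell_n=\frac1{2\tau}\int_{-\tau}^{\tau}t\circ\phi^n_s\,ds .$$
Then $\ell_n$ converges to $t$, and its derivative $(t\circ\phi^n_\tau-t\circ\phi^n_{-\tau})/2\tau$ along $\phi^n$ converges to $1$. The set $S_n=\ell_n^{-1}(0)$ is locally a graph in a flow box of $\phi^n$. Hence it is a $3$-manifold, which is two-sided in $\RR^4$ and therefore orientable. Let $p\colon S_n\to\RR^3$ be the projection $y$.

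It suffices to find open embeddings $g_n$ of a neighborhood of $\overline\Delta_0$ into $S_n$ such that $pg_n$ converges to the inclusion. Indeed, $b_n(y,t)=\phi^n_t(g_n(y))$ then converges to $b$. Two points with the same image under $b_n$ are close, and they are equal because $\ell_n$ increases along the orbits. In the smooth case, replace $t$ by a $\sigma_n$-smooth function at distance less than $1/n$ in the definition of $\ell_n$. Then $S_n$ is smooth and transverse to the flow, and Theorem~\ref{thmmoise} makes $g_n$ smooth.

Sliding along the orbits of $\phi^n$ defines maps $\rho_n$ from $\Delta(R+1)\times[-\tau,\tau]$ to $S_n$ that fix the points of $S_n$ and converge to $(y,t)\mapsto(y,0)$. Set $j(y)=\rho_n(y,0)$. There are numbers $\varepsilon=\varepsilon_n\to0$ such that, over $\Delta(R+1)$, the map $pj$ is $\varepsilon$-close to the identity, and the homotopy $\rho_n(y,st)$, $s\in[0,1]$, from $jp$ to the identity of $S_n$ moves $p$ by less than $\varepsilon$. Consequently:
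\begin{itemize}
\item[$(*)$] the preimage under $p$ of a ball contained in $\Delta(R+1)$ is null-homotopic in the preimage of the $\varepsilon$-neighborhood of this ball.
\end{itemize}

We close up a part of $S_n$ in order to apply Theorem~\ref{thmalpha}. The image under $j$ of the sphere of radius $R+3\varepsilon$ lies in $\{R+2\varepsilon<|p|<R+4\varepsilon\}$, and $p/|p|$ has degree one on it. By the sphere theorem \cite[Theorem 4.3]{He}, this open set contains an embedded sphere $F$ on which $p/|p|$ has non-zero degree. By $(*)$, $F$ bounds a compact connected submanifold $M^0$ of $\{|p|<R+5\varepsilon\}$. Since the degree is not zero, $p(M^0)$ contains $0$. By $(*)$ again, $\{|p|<R+\varepsilon\}$ lies in one component of $S_n\setminus F$, so it lies in $M^0$.

Let $M_n$ be the union of $M^0$ and a ball glued along $F$, which we call the cap. Let $\Lambda\cong S^3$ be the quotient of $\RR^3$ in which $\{|y|\ge R\}$ is collapsed to a point $\infty$. Then $p$ induces $\pi_n\colon M_n\to\Lambda$, with the cap mapped to $\infty$. We claim that every neighborhood $O$ of a point $z\in\Lambda$ contains a neighborhood $O'$ of $z$ such that $\pi_n^{-1}(O')$ is non-empty and null-homotopic in $\pi_n^{-1}(O)$ for large $n$.

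For $z\neq\infty$, this follows from $(*)$. For $z=\infty$ and a small $\eta>0$, let $E^0_\eta=M^0\cap\{|p|>R-\eta\}$, and let $E_\eta$ be the union of $E^0_\eta$ and the cap. In $S_n$, deform the inclusion of $E^0_\eta$ to $jp$, and then slide $p$ radially to the sphere of radius $R+7\varepsilon$. This pushes $E^0_\eta$ out of $M^0$, within $\{|p|>R-2\eta\}$. Compose with a map $S_n\to M_n$ that is the identity on $M^0$ and sends the complement to the cap. We see that $E^0_\eta$ is null-homotopic in $E_{2\eta}$. So the inclusion $E_\eta\subset E_{2\eta}$ factors through $E_\eta/E^0_\eta=S^3$ up to homotopy, and the inclusion $E_\eta\subset E_{4\eta}$ factors as
$$E_\eta\to S^3\to E_{2\eta}\to S^3\to E_{4\eta}.$$
As a proper open subset of the connected manifold $M_n$, the set $E_{2\eta}$ has trivial $H_3$. Thus the map between the two spheres has degree zero, and the claim follows.

The claim allows us to lift maps from complexes of dimension at most $4$ through $\pi_n$, simplex by simplex and relative to a given lift on a subcomplex, with an error that tends to zero. This is the usual argument for cell-like maps \cite{La}. Lifting the identity of $\Lambda$, and then a homotopy defined on $M_n\times[0,1]$, shows that $\pi_n$ is an $\varepsilon'_n$-equivalence with $\varepsilon'_n\to0$. Theorem~\ref{thmalpha} provides homeomorphisms $M_n\to\Lambda$ whose distance to $\pi_n$ tends to zero. Their inverses restrict to the required $g_n$.
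\eop

\section{Towards the invariance of the smooth structure}

\subsection{Functions that increase along the orbits}

A \emph{boxed set} for a flow is a finite disjoint union $B$ of compact sets, each of which is given with a flow box that contains it. Near $B$, these boxes define a smooth structure, the \emph{box structure}, in which the flow is generated by a vector field $\partial_t$.

\begin{lemma}\label{lemlyap}
Let $\phi$ be a flow and let $K$ be compact. Let $O$ be an open set, covered by flow boxes, that meets $\phi_{]0,\infty[}(x)$ for every $x\in K$. Then there is a finite union $D\subset O$ of disjoint transverse balls with the following property. Every neighborhood of $D$ contains a boxed set $B$ for which there is a function $f$ on $X$ that is differentiable along $\phi$, is smooth near $B$ for the box structure, and satisfies $\dot f>0$ on $K\setminus B$. If $\phi$ is smooth, then the boxes and $f$ can be chosen smooth.
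\end{lemma}
\bp
By compactness, there are finitely many transverse balls in $O$ such that every point of $K$ reaches the interior of one of them at a positive time. We make them disjoint, one at a time. Let $D'$ be the union of the balls already treated, and let $b(\overline\Delta\times\{0\})$ be the next one. The compact set $D'$ meets every orbit segment in finitely many points. So every $y\in\overline\Delta$ is the center of a closed ball $\Delta_y$ such that $b(\Delta_y\times I_y)\subset O\setminus D'$ for an interval $I_y$ of positive numbers. Cover $\overline\Delta$ by the interiors of finitely many $\Delta_y$, and replace the next ball by the balls $b(\Delta_y\times\{t_y\})$, with distinct $t_y\in I_y$. In the end, this yields $D$.

Thicken the interiors of the balls of $D$ by a very short time, to get an open set $T$ whose closure $B$ is boxed. Let $\chi\ge0$ be a continuous function that is positive exactly on $T$. There is $L>0$ such that $\phi_{]0,L[}(x)$ meets $T$ for all $x\in K$. The function
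$$f=\int_0^L(L-s)\,\chi\circ\phi_s\,ds\qquad\mbox{satisfies}\qquad \dot f=\int_0^L\chi\circ\phi_s\,ds-L\chi .$$
Thus $\dot f>0$ on the compact set $K\setminus T$. This persists when $f$ is smoothed near $B$ by convolution. In the smooth case, choose the boxes and $\chi$ smooth.
\eop

\subsection{The key proposition}

\begin{proposition}\label{propkey}
Let $\phi^n\to\phi$ be as in Lemma~\ref{lembox}. Let $B\subset K$ be compact sets that are covered by flow boxes of $\phi$. Let $f$ be differentiable along $\phi$, with $\dot f>0$ on $K\setminus B$. Let $u_n$ be open embeddings defined near $B$ that converge to the inclusion and locally conjugate $\phi$ to $\phi^n$.
\begin{enumerate}
\item There are homeomorphisms $H_n$ of $X$, which are isotopic to $\Id$ and converge to $\Id$, and functions $f_n$ differentiable along $\phi^n$, such that
$$H_n=u_n\mbox{ near }B,\qquad f_nH_n=f\mbox{ near }K,\qquad \dot f_n>0\mbox{ on }H_n(K\setminus B).$$
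\item Assume also that $\phi$ and $f$ are smooth for a structure $\sigma$, that $\phi^n$ is smooth on a fixed neighborhood of $K$ for a structure $\sigma_n$, and that $u_n$ is smooth from $\sigma$ to $\sigma_n$. Then an isotopy supported away from $B$ makes $H_n$ smooth near $K$, from $\sigma$ to $\sigma_n$.
\end{enumerate}
\end{proposition}

When $B$ is boxed, Lemma~\ref{lembox} provides the embeddings $u_n=b_nb^{-1}$ near each piece of $B$.

\medskip

\bp
Choose functions $\theta_0,\dots,\theta_m$, differentiable along $\phi$, whose sum is $1$ near $K$. We require that $\theta_0$ be supported in the domain of the $u_n$, and that every other $\theta_i$ vanish near $B$ and be compactly supported in a flow box $b^i$. Set $e_{0,n}=u_n$, and set $e_{i,n}=b^i_n(b^i)^{-1}$ for $i>0$, with $b^i_n$ given by Lemma~\ref{lembox}. Define
$$f_n=\sum_{i=0}^m(\theta_if)\circ e_{i,n}^{-1},$$
where each term is extended by zero. Since the $e_{i,n}$ locally conjugate the flows, $f_n$ is differentiable along $\phi^n$, and $(f_n,\dot f_n)$ converges to $(f,\dot f)$ near $K$. Moreover, $f_nu_n=f$ near some compact neighborhood $B^+$ of $B$.

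Let $x\in K\setminus\Int B^+$. Take a small flow box $b$ around $x$ on which $\dot f$ has a positive lower bound, and flow boxes $b_n\to b$ from Lemma~\ref{lembox}. The maps
$$F(y,t)=\big(y,fb(y,t)\big)\qquad\mbox{and}\qquad F_n(y,t)=\big(y,f_nb_n(y,t)\big)$$
are open embeddings, and $F_n\to F$. Thus $v_n=b_nF_n^{-1}Fb^{-1}$ is defined near $x$, converges to the inclusion, and satisfies $f_nv_n=f$. In the chart $Fb^{-1}$, the function $f$ is the last coordinate. Cover $K\setminus\Int B^+$ by finitely many small compact neighborhoods of such points. Starting from $u_n$ near $B^+$, apply Lemma~\ref{lemglue} once for each of them. We obtain embeddings $w_n$ near $K\cup B^+$ that converge to the inclusion, with $f_nw_n=f$ and $w_n=u_n$ near $B^+$. Theorem~\ref{thmek}, applied in $X$, gives $H_n=\gamma_1(w_n)$.

On $H_n(K\setminus\Int B^+)$, the function $\dot f_n$ is positive by uniform convergence. Near $B^+$ we have $\dot f_nH_n=\dot f$, because $H_n$ conjugates the flows there. This proves the first assertion.

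In the smooth case, choose the $\theta_i$, the $b^i$ and the $b^i_n$ smooth. Then $f_n$ is smooth for $\sigma_n$. Let $Y$ be an open neighborhood of $K\setminus\Int B^+$ on which $f_nH_n=f$, $\dot f>0$ and $\dot f_nH_n>0$. Apply Lemma~\ref{lemlevel} to $H_n\colon Y\to H_n(Y)$, with the closed set $Y\cap B^+$ and the compact set $K\setminus\Int B^+$.
\eop

\subsection{Proof of Theorem~\ref{thmzeros}}\label{subpfzeros}

Assume that the first condition does not imply the second one, for any $\varepsilon$. Pulling back by the homeomorphisms gives smooth structures $\sigma_n$ on $X$ and $\sigma_n$-smooth flows $\phi^n\to\phi$, such that no $(X,\sigma_n)$ is of the form $X\sharp\Sigma$. Let $K$ be the complement of small open coordinate balls around the zeros. Lemma~\ref{lemlyap}, with $O$ the complement of the zeros, provides $B$ and $f$. Apply Lemma~\ref{lembox} and Proposition~\ref{propkey} to $B\subset K\cup B$. We get a homeomorphism $X\to(X,\sigma_n)$ that is smooth near $K$. So $(X,\sigma_n)$ is obtained by filling the boundary spheres of $K$ with smooth manifolds homeomorphic to balls. It is thus a connected sum of $X$ and homotopy spheres, which is a contradiction.

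Conversely, multiply the vector field by a function with values in $[0,1]$ that vanishes on a small ball around a zero and equals $1$ outside a slightly larger ball. By Gronwall's inequality, the new flow converges to $\phi$ as the balls shrink. By Freedman's theorem \cite{Fr}, there is a homeomorphism $X\to X\sharp\Sigma$ that is the identity outside a still smaller ball. It conjugates the new flow to a smooth flow.
\eop

\section{On the map $c$}

We now construct the inverse of the map of Theorem~\ref{thmmain}, as a map $c\colon\CF(X)\to\CS(X)$.

\subsection{The map $c$ for marked flows}

\begin{definition}
A \emph{marking} of $\phi\in\CF(X)$ is a pair $(B,f)$, where $B$ is a boxed set and $f\colon X\to\RR$ is differentiable along $\phi$, is smooth near $B$ for the box structure, and satisfies $\dot f>0$ outside $B$. A pair $(\sigma,W)$ made of a smooth structure on $X$ and a smooth vector field is \emph{adapted} to the marking if
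\begin{itemize}
\item near $B$, $\sigma$ is the box structure and $W=\partial_t$,
\item $f$ is smooth for $\sigma$, and $Wf>0$ outside $B$.
\end{itemize}
\end{definition}

Markings exist by Lemma~\ref{lemlyap}. An adapted field $W$ has no zero.

\begin{lemma}\label{lemadapted}
Every marking has adapted pairs, and they all have the same class $c(B,f)$ in $\CS(X)$.
\end{lemma}
\bp
Let $(\sigma,W)$ and $(\sigma',W')$ be adapted. The two structures agree near $B$, and $f$ is a submersion for both of them on $X\setminus B$. By Lemma~\ref{lemlevel}, the identity is isotopic to a diffeomorphism $g$ from $\sigma$ to $\sigma'$ that preserves $f$ and is the identity near $B$. The convex combinations of $g_*W$ and $W'$ are adapted, so they do not vanish.

For the existence, let $B^+$ be a compact neighborhood of $B$ near which $f$ is smooth for the box structure. For $a\in\RR$, the set $f^{-1}(a)\setminus B$ is a $3$-manifold with a smooth structure near $B^+$. Extend this structure by Theorem~\ref{thmmoise}. Let $I$ be a short open interval around $a$. Outside a smaller neighborhood of $B$, short orbit segments project $f^{-1}(I)$ to this $3$-manifold. This projection and $f$ define a smooth structure, which agrees with the box structure near $B^+$. So $f^{-1}(I)$ has a smooth structure that extends the box structure, and for which $f$ is a submersion outside $B$.

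Cover $f(X)$ by consecutive closed intervals, each of which lies in such an $I$. By Lemma~\ref{lemlevel}, the two structures that meet at a separating level can be made to agree near this level, by a level-preserving isotopy supported close to it and away from $B^+$. They now glue to a structure $\sigma$. A partition of unity provides $W$.
\eop

\begin{lemma}\label{lemswitch}
If $(\sigma,W)$ is adapted to a marking $(B,f)$ of $\phi$, then $\phi$ and the flow $\omega$ of $W$ are joined by a path in $\CF(X)$.
\end{lemma}
\bp
The two flows agree near $B$, and both increase $f$ outside $B$. For $a\in\RR$, let $\psi^a$ follow $\phi$ on $\{f<a\}$ and $\omega$ on $\{f>a\}$. More precisely, $\psi^a$ is the common flow near $B$. Near a point of $f^{-1}(a)\setminus B$, the level is a $3$-manifold, and $\psi^a$ is defined by the flow box that maps $(y,t)$, for $y$ in the level, to $\phi_t(y)$ if $t\le0$ and to $\omega_t(y)$ if $t\ge0$. These local flows are compatible, so they define $\psi^a\in\CF(X)$. Outside $B$, the time that a point $x$ needs to reach a nearby level $a$ is continuous in $(a,x)$. Hence $\psi^a$ depends continuously on $a$. It is $\omega$ for $a<\min f$, and it is $\phi$ for $a>\max f$.
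\eop

\subsection{Independence of the marking}

\begin{proposition}\label{propind}
The class $c(B,f)$ only depends on $\phi$. We denote it by $c(\phi)$.
\end{proposition}
\bp
First, $c(B,f)$ does not change when $B$ is enlarged, as long as we keep a marking with the same $f$ and the same box structure near $B$. Indeed, a pair that is adapted to the larger marking is adapted to the smaller one.

Second, we show that $c(B,f_0)=c(B,f_1)$ for two markings with the same boxed set. Choose small compact neighborhoods $B^+\subset\Int B^{++}$ of $B$ near which $f_0$ and $f_1$ are smooth. Let $\theta$ be a smooth function that equals $1$ near $B^+$ and is supported in $\Int B^{++}$. Pass from $f_0$ to $f_1$ by adding, alternately,
$$\tfrac1m\,\theta\,(f_1-f_0)\qquad\mbox{and}\qquad\tfrac1m\,(1-\theta)(f_1-f_0).$$
For large $m$, every intermediate function $g$ has a positive derivative on the closure of $X\setminus B^+$, and $c(B^+,g)=c(B^{++},g)$. A step of the first kind does not change the pairs that are adapted to $(B^{++},g)$.

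In a step of the second kind, the two functions $g_0$ and $g_1$ agree near $B^+$. Every maximal orbit arc of $X\setminus B^+$ has finite length. The functions $g_s=(1-s)g_0+sg_1$ increase on it, and they agree near its ends. For $x$ on this arc, let $G_s(x)$ be the point of the arc where $g_s$ takes the value $g_0(x)$. This defines an isotopy $(G_s)$ of $X$ that is the identity near $B^+$. The homeomorphism $G_1$ maps the pairs adapted to $(B^+,g_0)$ to the pairs adapted to $(B^+,g_1)$. This proves the second point.

Third, let $(B_0,f_0)$ and $(B_1,f_1)$ be markings with $B_0\cap B_1=\emptyset$. By the second point, we may perturb $f_0$ and $f_1$ so that both are smooth near $B_0\cup B_1$. Then
$$c(B_0,f_0)=c(B_0\cup B_1,f_0)=c(B_0\cup B_1,f_1)=c(B_1,f_1).$$

Finally, consider two arbitrary markings. No forward orbit stays in a boxed set, or in a finite union of transverse balls. So Lemma~\ref{lemlyap}, with $K=X$, provides unions of transverse balls
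$$D_0\subset X\setminus B_0,\qquad D_1\subset X\setminus B_1,\qquad D_2\subset X\setminus(D_0\cup D_1).$$
Consecutive sets of the sequence $B_0,D_0,D_2,D_1,B_1$ are disjoint. Choose markings whose boxed sets are close to the $D_i$, and apply the third point four times.
\eop

\subsection{Proofs of Theorem~\ref{thmmain} and of its corollaries}\label{subpfmain}

\begin{proposition}\label{proploc}
The map $c\colon\CF(X)\to\CS(X)$ is locally constant.
\end{proposition}
\bp
Let $\phi^n\to\phi$ in $\CF(X)$, and let $(B,f)$ be a marking of $\phi$. Apply Proposition~\ref{propkey} with $K=X$ and $u_n=b_nb^{-1}$. Then $(H_n(B),f_n)$, with the boxes $b_n$, is a marking of $\phi^n$. The homeomorphism $H_n$ maps the pairs adapted to $(B,f)$ to pairs adapted to this marking, and it is isotopic to $\Id$. So $c(\phi^n)=c(\phi)$ for large $n$.
\eop

\noindent{\sc Proof of Theorem~\ref{thmmain}:}
A smooth homotopy of nowhere zero vector fields yields a path in $\CF(X)$, and so does conjugation by an isotopy. So the map of the theorem is well defined. It is onto by Lemmas~\ref{lemadapted} and \ref{lemswitch}.

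If $\phi$ is the flow of $(\sigma,V)$, Lemma~\ref{lemlyap} provides a smooth marking, to which $(\sigma,V)$ is adapted. Thus $c(\phi)$ is the class of $(\sigma,V)$. By Proposition~\ref{proploc}, $c$ is constant on every topological combing. So it induces the inverse map. The topological combings are the fibers of $c$, which are open.
\eop

\noindent{\sc Proof of Corollary~\ref{corrig}:}
If $\varepsilon<\min_x\max_{|s|\le1}d(x,\phi_s(x))$, then $V'$ has no zero. If $\varepsilon$ is small enough, then $c(h^{-1}\phi'h)=c(\phi)$. This says that $h\circ g$ is a diffeomorphism that preserves the combings, for some $g$ isotopic to $\Id$.
\eop

\noindent{\sc Proof of Corollary~\ref{corinf}:}
The manifold $X=K3\,\sharp\,12(S^1\times S^3)$ has Euler characteristic zero. Let $Y_1,Y_2,\dots$ be pairwise non-diffeomorphic smooth manifolds homeomorphic to $K3$ \cite{FS}, and set $X_i=Y_i\,\sharp\,12(S^1\times S^3)$.

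Surgery on any twelve disjoint framed circles of $X_i$ that represent a free basis of $\pi_1(X_i)$ yields $Y_i$. Indeed, every automorphism of this free group is induced by a diffeomorphism, homotopic links are isotopic in dimension four, and twists along the spheres $\{*\}\times S^3$ change the framings. So the $X_i$ are pairwise non-diffeomorphic.

Fix homeomorphisms $h_i\colon X\to X_i$ and a class of nonsingular path fields on $X$. Its image under $h_i$ is induced by the flow $\phi^i$ of a nowhere zero vector field on $X_i$. The flows $h_i^{-1}\phi^ih_i$ induce the given class, and Theorem~\ref{thmmain} shows that their topological combings are distinct.
\eop

\section{Vector fields with hyperbolic zeros}\label{sechyp}

\subsection{On blocks}

Let $z$ be a hyperbolic zero of a smooth vector field, with a stable manifold of dimension $k$. A \emph{block} around $z$ is a compact connected neighborhood $N$ of $z$ that contains no full orbit other than $z$, and that is a smooth manifold with corners whose boundary is $E^-\cup L\cup E^+$. Here the flow enters transversally through $E^-$ and exits transversally through $E^+$, and $L$ is a union of orbit segments from $\partial E^-$ to $\partial E^+$. The points of $E^-$ whose forward orbits stay in $N$ form a smooth $(k-1)$-sphere, the \emph{core} of $E^-$. The block is \emph{standard} if $E^-$ and its core form a pair homeomorphic to $(S^{k-1}\times D^{4-k},S^{k-1}\times\{0\})$.

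Small standard blocks exist. Choose coordinates $(v,w)\in\RR^k\times\RR^{4-k}$ in which the factors are the local stable and unstable manifolds, and in which $|v|$ decreases and $|w|$ increases along the flow. Let $E^-$ be a tubular neighborhood of $\{w=0\}$ in a level $\{|w|^2-|v|^2=-\delta\}$, let it flow up to the level $\delta$, and take the closure of the union of these orbit segments and $z$. When $k=0$, take a small ball $\{|w|^2\le\delta\}$.

\begin{lemma}\label{lemball}
After its corners are smoothed, a standard block is diffeomorphic to the $4$-ball.
\end{lemma}
\bp
As in Morse theory \cite{Sm}, the flow shows that a block is obtained from $E^-\times[0,1]$ by attaching a $k$-handle $\{|v|\le\delta,|w|\le\delta\}$ along the core. In dimension three, homeomorphic smooth pairs are diffeomorphic. So $E^-$ is a tubular neighborhood of its core, and the block is the union of the handle and a collar.
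\eop

\subsection{Proof of Theorem~\ref{thmhyp}}

Let $h\colon X\to X'$ be a topological equivalence from $V$ to $V'$. Let $\phi$ and $\phi'$ be their flows, and let $Z$ be the zero set of $V$.

We first adjust the time. Outside $Z$ we have $h(\phi_sx)=\phi'_{a(x,s)}(hx)$, where $a$ is continuous, $a(x,\cdot)$ is an increasing homeomorphism of $\RR$, and $a(x,s+r)=a(x,s)+a(\phi_sx,r)$. Set
$$h_1(x)=\phi'_{\bar a(x)}(hx),\qquad \bar a(x)=\int_0^1a(x,r)\,dr.$$
Then $h_1(\phi_sx)=\phi'_{A(s)}(hx)$, where $A(s)=\int_s^{s+1}a(x,r)\,dr$ has derivative $a(\phi_sx,1)>0$. So $h_1$ maps every orbit bijectively to its image under $h$. Since $h_1(x)$ lies in $h(\phi_{[0,1]}x)$, the map $h_1$ extends continuously to $Z$. It is therefore a homeomorphism, and we use it to identify $X'$ with $X$.

Now $X$ has two smooth structures $\sigma$ and $\sigma'$. Outside $Z$, the flow $\phi$ is generated by $\mu V'$ for a continuous positive function $\mu$. Choose $\sigma'$-smooth functions $\mu_n$ on $X\setminus Z$ with $|\mu_n/\mu-1|<1/n$. The flow $\phi^n$ of $\mu_nV'$ satisfies $\phi^n_s(x)=\phi_{s'}(x)$ with $|s'-s|\le|s|/n$. Hence it extends continuously to $X$, it has the same oriented orbits as $\phi$, and $\phi^n\to\phi$.

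Choose small disjoint standard blocks for $V$ around the zeros, and let $N$ be one of them. We construct embeddings $u_n$ near $\partial N$ as in Proposition~\ref{propkey}, which are smooth from $\sigma$ to $\sigma'$. Let $\hat E^\pm$ be open transversals slightly larger than $E^\pm$. The foliation by orbits is smooth for both $\sigma$ and $\sigma'$. So $\hat E^\pm$ inherits two transverse smooth structures, and the holonomy $\kappa$ along $L$, from a neighborhood of $\partial E^-$ to a neighborhood of $\partial E^+$, is smooth for both.

By Theorem~\ref{thmmoise}, there are homeomorphisms $d_n^-\to\Id$ of $\hat E^-$ that are smooth from $\sigma$ to $\sigma'$ on a fixed neighborhood of $E^-$. By Theorems~\ref{thmek} and \ref{thmmoise}, there are similar homeomorphisms $d_n^+$ of $\hat E^+$ with $d_n^+=\kappa d_n^-\kappa^{-1}$ near $\partial E^+$. Averaging the time coordinate, as in the proof of Lemma~\ref{lembox}, gives $\sigma'$-smooth transversals $S_n^\pm$ that converge to $\hat E^\pm$ near $E^\pm$. Let $j_n^\pm$ be the projection to $S_n^\pm$ along short orbit segments. Near $E^-\cup L$, set
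$$u_n(\phi_sx)=\phi^n_s(j_n^-d_n^-x),\qquad x\in\hat E^-.$$
For $x\in\hat E^+$ near $\partial E^+$, this gives $u_n(x)=\phi^n_{r_n(x)}(j_n^+d_n^+x)$, with smooth functions $r_n\to0$. Extend $r_n$ near $E^+$ with a fixed cut-off function, and set
$$u_n(\phi_sx)=\phi^n_{s+r_n(x)}(j_n^+d_n^+x),\qquad x\in\hat E^+,$$
near $E^+$. The two formulas agree where both apply, and they define the required $u_n$.

Let $K$ be the complement of the interiors of the blocks. Apply Lemma~\ref{lemlyap} with $O=X\setminus(Z\cup\partial K)$ to get a boxed set $B_0\subset O$ and a smooth function $f$. Define $u_n$ near $B_0$ by Lemma~\ref{lembox}. Proposition~\ref{propkey}, applied to $B_0\cup\partial K\subset B_0\cup K$, yields a homeomorphism $G_n$ of $X$ that is smooth near $K$ from $\sigma$ to $\sigma'$, and that equals $u_n$ near $\partial K$.

It remains to identify $N'=G_n(N)$ for each block $N$. The isotopy from $H_n$ to $G_n$ is supported away from $\partial N$, so $N'=H_n(N)$. Since $H_n\to\Id$, the set $N'$ is a neighborhood of the zero that lies in a slightly larger block than $N$. So it contains no other full orbit. Its boundary $u_n(\partial N)$ is made of $\sigma'$-smooth transversals and of orbit segments. Thus $N'$ is a block for $V'$.

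The entrance set of $N'$ is $j_n^-d_n^-(E^-)$, and its core is the image under $j_n^-$ of the core of $E^-$, because $V$ and $V'$ have the same orbits. By Theorem~\ref{thmek}, $d_n^-$ agrees near $\partial E^-$ with a small homeomorphism that is supported away from the core. This homeomorphism maps $E^-$ onto $d_n^-(E^-)$. So $N'$ is standard.

By Lemma~\ref{lemball}, both $(X,\sigma)$ and $(X,\sigma')$ are obtained from the smooth manifold $K$, with smoothed corners, by gluing $4$-balls to its boundary. Every diffeomorphism of $S^3$ extends to the $4$-ball \cite{Ce}. Therefore they are diffeomorphic.
\eop

\begin{thebibliography}{Ham}
\bibitem[BP]{BP} R. Benedetti, C. Petronio, \emph{Branched standard spines of 3-manifolds}, Lecture Notes in Math. 1653, Springer, 1997.
\bibitem[Bi]{Bi} R. H. Bing, Locally tame sets are tame, \emph{Ann. of Math.} 59 (1954), 145--158.
\bibitem[Br]{Br} R. F. Brown, Path fields on manifolds, \emph{Trans. Amer. Math. Soc.} 118 (1965), 180--191.
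\bibitem[Ce]{Ce} J. Cerf, \emph{Sur les diff\'eomorphismes de la sph\`ere de dimension trois $(\Gamma_4=0)$}, Lecture Notes in Math. 53, Springer, 1968.
\bibitem[Ch]{Ch} W. C. Chewning, A dynamical system on $E^4$ neither isomorphic nor equivalent to a differential system, \emph{Bull. Amer. Math. Soc.} 80 (1974), 150--153.
\bibitem[CO]{CO} W. C. Chewning, R. S. Owen, Local sections of flows on manifolds, \emph{Proc. Amer. Math. Soc.} 49 (1975), 71--77.
\bibitem[EK]{EK} R. D. Edwards, R. C. Kirby, Deformations of spaces of imbeddings, \emph{Ann. of Math.} 93 (1971), 63--88.
\bibitem[ER]{ER} J. M. Espinar, H. Rosenberg, Closed 4-manifolds foliated by hyperplanes, arXiv:2606.08005.
\bibitem[FS]{FS} R. Fintushel, R. Stern, Knots, links, and 4-manifolds, \emph{Invent. Math.} 134 (1998), 363--400.
\bibitem[Fr]{Fr} M. H. Freedman, The topology of four-dimensional manifolds, \emph{J. Differential Geom.} 17 (1982), 357--453.
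\bibitem[GP]{GP} V. Galkin, O. Pochinka, Topology of 4-manifolds that admit non-singular flows with saddle orbits of the same index, arXiv:2511.19968.
\bibitem[Go]{Go} R. E. Gompf, Quotient manifolds of flows, arXiv:1501.00169.
\bibitem[Ham]{Ham} A. J. S. Hamilton, The triangulation of 3-manifolds, \emph{Quart. J. Math. Oxford} 27 (1976), 63--70.
\bibitem[Hat]{Hat} A. Hatcher, A proof of the Smale conjecture, $\mathrm{Diff}(S^3)\simeq O(4)$, \emph{Ann. of Math.} 117 (1983), 553--607.
\bibitem[He]{He} J. Hempel, \emph{3-Manifolds}, Ann. of Math. Studies 86, Princeton, 1976.
\bibitem[Ja]{Ja} W. Jakobsche, Approximating homotopy equivalences of 3-manifolds by homeomorphisms, \emph{Fund. Math.} 130 (1988), 157--168.
\bibitem[Ka]{Ka} V. Kapovitch, Perelman's stability theorem, \emph{Surveys in Differential Geometry} XI (2007), 103--136.
\bibitem[KS]{KS} R. C. Kirby, L. C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, Princeton, 1977.
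\bibitem[La]{La} R. C. Lacher, Cell-like mappings I, \emph{Pacific J. Math.} 30 (1969), 717--731.
\bibitem[Le]{Le} C. Lescop, On homotopy invariants of combings of three-manifolds, \emph{Canad. J. Math.} 67 (2015), 152--183.
\bibitem[LN]{LN} A. Lytchak, K. Nagano, Topological regularity of spaces with an upper curvature bound, arXiv:1809.06183.
\bibitem[Mo]{Mo} E. E. Moise, Affine structures in 3-manifolds V, \emph{Ann. of Math.} 56 (1952), 96--114.
\bibitem[Mu]{Mu} J. Munkres, Obstructions to the smoothing of piecewise-differentiable homeomorphisms, \emph{Ann. of Math.} 72 (1960), 521--554.
\bibitem[Na]{Na} J. Nash, A path space and the Stiefel--Whitney classes, \emph{Proc. Nat. Acad. Sci. U.S.A.} 41 (1955), 320--321.
\bibitem[Pr]{Pr} A. O. Prishlyak, Gradient like Morse--Smale dynamical systems on 4-manifolds, arXiv:math/9904009.
\bibitem[Si]{Si} L. C. Siebenmann, Deformation of homeomorphisms on stratified sets, \emph{Comment. Math. Helv.} 47 (1972), 123--163.
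\bibitem[Sm]{Sm} S. Smale, On gradient dynamical systems, \emph{Ann. of Math.} 74 (1961), 199--206.
\bibitem[Wh]{Wh} H. Whitney, Regular families of curves, \emph{Ann. of Math.} 34 (1933), 244--270.
\bibitem[Wi]{Wi} F. W. Wilson, On the minimal sets of non-singular vector fields, \emph{Ann. of Math.} 84 (1966), 529--536.
\end{thebibliography}
\end{document}
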